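# Higher Powers Cost Little More Than Squares: Waring's Problem for Fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** The level and the Pythagoras number of a field count the squares needed to represent $-1$ and an arbitrary sum of squares. Their analogues $s_d$ and $p_d$ for an even exponent $d$ are finite whenever $s_2$ and $p_2$ are. The classical bounds rest on Hilbert's identities and are polynomials whose degree grows with $d$. We show that the true exponent is one. For every even $d$ and every $\varepsilon>0$, we prove that $s_d\le C s_2^{1+\varepsilon}$ in all fields and $p_d\le C p_2^{1+\varepsilon}$ in all fields of characteristic zero, where $C$ depends only on $d$ and $\varepsilon$. We also show that the product of two generic sums of $N$ $d$-th powers has length $N^{1+o(1)}$ as a sum of $d$-th powers of rational functions, over every formally real field. Becker's conjecture predicts the length $N^2$. It therefore fails over $\mathbb Q$ and $\mathbb R$ in every even degree $d\ge 4$, which answers a question of Huang, Liu, Lu and Tang.

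## I. Introduction

Waring's problem for a field $K$ asks how many terms are needed to write an element as a sum of $d$-th powers. Two invariants measure this. The *$d$-th level* $s_d(K)$ is the number of terms needed for $-1$. The *$d$-th Pythagoras number* $p_d(K)$ is the least number of terms that suffices for every sum of $d$-th powers. This paper concerns even $d$.

For squares there is a well-developed theory. Pfister [1] showed that the nonzero sums of $2^n$ squares form a group, and that the finite levels of fields are exactly the powers of two. He also proved that $p_2(\mathbb R(X_1,\dots,X_n))\le 2^n$ [2]. No comparable structure is known for higher powers, so it is natural to estimate $s_d$ and $p_d$ through $s_2$ and $p_2$.

Joly [3] proved that $s_d$ is finite when $s_2$ is, and Becker [4] proved the same for Pythagoras numbers. The passage from squares to $d$-th powers uses Hilbert's identities [5], which express $(X_1^2+\dots+X_N^2)^{d/2}$ as a positive combination of $d$-th powers of linear forms. Every such identity has at least $\binom{N+d/2-1}{d/2}$ terms [6], so a bound obtained in this way grows at least like $N^{d/2}$. Later work has treated rational functions of one variable [7], lower bounds for function fields [8], and polynomial rings [9], [10]. To our knowledge, no subquadratic bound for general fields has been published, even for $d=4$.

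A related problem is whether Pfister's multiplication law has any counterpart in higher degree. Consider an identity
$$
(X_1^d+\dots+X_r^d)(Y_1^d+\dots+Y_s^d)=Z_1^d+\dots+Z_n^d,\qquad Z_i\in F(X,Y). \tag{1}
$$
Expanding the product gives $n=rs$. *Becker's conjecture*, recorded in [11], asserts that $n\ge rs$ whenever $d>2$ and the characteristic of $F$ does not divide $d!$. Gude [12] confirmed some cases over $\mathbb Q$, including $d=4$ with $rs\le15$. Huang, Liu, Lu and Tang [13] recently gave counterexamples in odd degree and over certain nonreal fields. For formally real $F$ and even $d\ge4$, they proved the conjecture for polynomial $Z_i$ and left the rational case open [13, Question 5.1]. *Our goal is to determine the exponent of growth in both problems.*

We use a recursion in place of a Hilbert identity in $N$ variables. A sum of $N$ squares is cut into a fixed number $m$ of blocks. From the Gram matrix of the blocks we form $3m$ Cauchy–Schwarz determinants, each of which is a sum of only $N/m$ squares. The original problem reduces to these $3m$ smaller problems, up to remainders that involve a bounded number of variables. This gives the exponent $\log(3m)/\log m$, which tends to one. The recurrence, and the use of evaluation points to keep the number of subproblems linear in $m$, are familiar from Toom's multiplication algorithm [14].

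***Contributions:***

- We prove that $s_d(K)\le C\,s_2(K)^{1+\varepsilon}$ for every nonreal field (Theorem 3).
- We prove that $\tfrac12p_2(K)\le p_d(K)\le C\,p_2(K)^{1+\varepsilon}$ for every field of characteristic zero (Theorem 4). *Thus the exponent relating $d$-th powers to squares is one, for every even $d$.*
- For formally real $F$, we show that the least $n$ in (1) is $\max(r,s)^{1+o(1)}$ (Theorem 5). *Thus Becker's conjecture fails over every formally real field, in every even degree $d\ge4$.*
- We show that Hilbert's identities can be shortened to $O(N^{1+\varepsilon})$ terms if rational functions are allowed in place of linear forms (Theorem 5).

***Notations:*** Throughout, $d=2k\ge4$ is a fixed even integer. For vectors over a field we write
$$
\langle a,b\rangle=\sum_i a_ib_i,\qquad |a|^2=\langle a,a\rangle,\qquad |a|^d=(|a|^2)^k,\qquad S(a)=\sum_i a_i^d .
$$
Vectors are padded with zeros when necessary. The letter $C$ denotes a constant that depends only on $d$ and $\varepsilon$, and its value may change from one statement to the next.

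## II. Problem Setup

### A. Lengths and Orderings

For $f\in K$, let $\ell_d(f)$ be the least number of $d$-th powers in $K$ whose sum is $f$, and put $\ell_d(f)=\infty$ if there is no such sum. Then $s_d(K)=\ell_d(-1)$, and $p_d(K)$ is the supremum of the finite values of $\ell_d$. The function $\ell_d$ is subadditive and submultiplicative. We write $D_n(K)$ for the set of sums of $n$ squares in $K$, including $0$.

A field is *real* (formally real) if $-1$ is not a sum of squares. By Artin–Schreier theory, a real field has an ordering, and an element that is nonnegative in every ordering is a sum of squares [15]. In an ordered field, every vector $a$ of length $n$ satisfies
$$
n^{1-k}|a|^d\le S(a)\le |a|^d. \tag{2}
$$

### B. Known Results

We use the following three published results.

***Fact 1*** (Pfister [1]; see also [15]): Let $n$ be a power of two. For every field $K$, the set $D_n(K)$ is closed under products and under inverses of nonzero elements. Every real field has an extension field $L$ with $s_2(L)=n$.

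***Fact 2*** (Becker [4]): Let $K$ be real.

- (a) If $\alpha\le f\le\beta$ in every ordering of $K$, for some positive rationals $\alpha,\beta$, then $f$ is a sum of $d$-th powers in $K$.
- (b) If $p_2(K)$ is finite, then so is $p_d(K)$.

***Fact 3*** (Colliot-Thélène and Jannsen; see [16]): For $c\ge2$, we have $p_2(\mathbb Q(X_1,\dots,X_c))\le2^{c+1}$.

By Facts 2 and 3, the number
$$
P(c)=p_d\big(\mathbb Q(X_1,\dots,X_c)\big)
$$
is finite for every $c\ge2$. The main theorems use only this finiteness.

### C. Functions of a Bounded Number of Variables

We need to substitute points into identities between rational functions, although individual summands may have poles there. A standard valuation argument allows this.

**Lemma 1:** *Let $K$ be a field, $\xi\in K^c$, and $q\ge2$ an even integer. Let $f\in K(X_1,\dots,X_c)$ be defined at $\xi$, and suppose that $f$ is a sum of $M$ $q$-th powers in $K(X_1,\dots,X_c)$.*

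- *(a) If $K$ is real, then $f(\xi)$ is a sum of $M$ $q$-th powers in $K$.*
- *(b) If $f(\xi)=0$ and $\nabla f(\xi)\ne0$, then $s_q(K)<M$.*

*Proof:* See Appendix A. ∎

Call $f\in\mathbb Q(X_1,\dots,X_c)$ *regular* if it can be written with a denominator that has no zero in $\mathbb R^c$. Sums, products and compositions of regular functions are regular. By Tarski's transfer principle, such a denominator has no zero over any real closed field. A regular function can therefore be evaluated at every point of $K^c$ when $K$ is real.

**Lemma 2:** *Let $c\ge2$ and $1\le m\le c$. Let $\Phi\in\mathbb Q(X_1,\dots,X_c)$ be regular, and suppose that for some constants $\alpha,\beta>0$,*
$$
\alpha\,S(X_1,\dots,X_m)\le\Phi\le\beta\,S(X_1,\dots,X_m)\qquad\text{on }\mathbb R^c .
$$
*Then $\ell_d(\Phi(\xi))\le P(c)$ for every real field $K$ and every $\xi\in K^c$.*

*Proof:* We may take $\alpha$ and $\beta$ rational. By transfer, the inequalities hold in the real closure of $\mathbb Q(X)$ with respect to any ordering. Fact 2(a) shows that $\Phi/S(X_1,\dots,X_m)$ is a sum of $d$-th powers in $\mathbb Q(X)$. Hence so is $\Phi$, and $P(c)$ terms suffice. Now apply Lemma 1(a). ∎

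The bound in Lemma 2 does not depend on the degree or the coefficients of $\Phi$. This matters because the functions below become more complicated at each step of the recursion, while the number of variables stays fixed.

## III. Short Representations of Bounded Multiples

In this section we show that multiplying a sum of $N$ $d$-th powers by a suitably bounded element increases its length only slightly. We first construct the determinants used in the recursion, then describe one step, and finally iterate.

Fix a power of two $m\ge2$. Let $\mathcal G$ be the set of real symmetric matrices $\Gamma=(\Gamma_{ii'})_{0\le i,i'\le m}$ with $\Gamma_{00}=1$. No positivity is assumed. We identify $\mathcal G$ with $\mathbb R^{m(m+3)/2}$ through its free entries, and put
$$
\rho(\Gamma)=\Gamma_{11}+\dots+\Gamma_{mm},\qquad b_j=(1,j,\dots,j^{m-1})\quad(1\le j\le3m).
$$

### A. Detecting a Negative Trace

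If $\rho(\Gamma)<0$, then $\Gamma$ is not a Gram matrix. The next result detects this with $3m$ bounded tests, uniformly in the size of the entries of $\Gamma$.

**Proposition 1:** *For every $R\ge1$ there are regular functions $\tau_1,\dots,\tau_{3m}$ on $\mathcal G$ and constants $B\ge1$, $\eta>0$ with the following properties.*

- *(i) $|\tau_j|\le B$ on $\mathcal G$ for every $j$.*
- *(ii) Let $K$ be real and $n$ a power of two. If $\Gamma$ is the Gram matrix of $x_0,\dots,x_m\in K^n$ with $|x_0|^2=1$, then $\tau_j(\Gamma)\in D_n(K)$ for every $j$.*
- *(iii) If $\Gamma\in\mathcal G$ satisfies $-R\le\rho(\Gamma)\le-1/R$ and $t\in\mathbb R^m$, then some $j$ satisfies both*
$$
\tau_j(\Gamma)\le-1\qquad\text{and}\qquad\langle b_j,t\rangle^d\ge\eta\,S(t).
$$

*Proof:* See Appendix B. ∎

### B. One Step of the Recursion

Call $\varphi\in\mathbb Q(T)$ *admissible* if it has no pole on the circle $\mathbb R\cup\{\infty\}$ and is strictly positive on the closed arc $[0,\infty]$. An admissible function is regular and bounded. It may take negative values on $(-\infty,0)$.

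**Proposition 2:** *For every admissible $\varphi$ there are an admissible $\psi$ and functions $\tau_j$ as in Proposition 1 such that*
$$
\Phi(t,\Gamma)=S(t)\,\varphi(\rho(\Gamma))-\sum_{j=1}^{3m}\langle b_j,t\rangle^d\,\psi(\tau_j(\Gamma)) \tag{3}
$$
*satisfies $\alpha S(t)\le\Phi(t,\Gamma)\le\beta S(t)$ on $\mathbb R^m\times\mathcal G$, for some constants $\alpha,\beta>0$.*

*Proof:* Choose $\alpha>0$ with $\varphi>2\alpha$ on $[0,\infty]$. The subset of the circle on which $\varphi\le2\alpha$ is compact and disjoint from $[0,\infty]$. It is therefore contained in $[-R,-1/R]$ for some $R\ge1$. Apply Proposition 1 with this $R$. Let $H$ be the maximum of $|\varphi|$ on the circle, and choose $V>0$ with $\sum_j\langle b_j,t\rangle^d\le V S(t)$ on $\mathbb R^m$.

We choose an admissible $\psi$ such that
$$
\psi\le\frac{\alpha}{V}\ \text{ on }\mathbb R,\qquad \psi\le-\frac{H+2\alpha}{\eta}\ \text{ on }[-B,-1]. \tag{4}
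$$
To see that this is possible, note that the arcs $[0,\infty]$ and $[-B,-1]$ are disjoint. Hence some continuous function on the circle is positive on $[0,\infty]$ and satisfies (4) with a uniform margin. By the Stone–Weierstrass theorem, it is a uniform limit of polynomials over $\mathbb Q$ in $1/(1+T^2)$ and $T/(1+T^2)$. Any sufficiently close approximant will do.

If $\varphi(\rho(\Gamma))>2\alpha$, the first inequality in (4) gives
$$
\Phi\ge2\alpha S(t)-\alpha S(t)=\alpha S(t).
$$
Otherwise $\rho(\Gamma)\in[-R,-1/R]$, and we take the index $j$ from Proposition 1(iii). Since $\tau_j(\Gamma)\in[-B,-1]$, this index contributes at least $(H+2\alpha)S(t)$ to $\Phi$. The other indices together contribute at least $-\alpha S(t)$. Thus
$$
\Phi\ge-HS(t)+(H+2\alpha)S(t)-\alpha S(t)=\alpha S(t).
$$
The upper bound holds because $\varphi$ and $\psi$ are bounded. ∎

### C. Iterating the Step

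The function (3) is regular and has $m(m+5)/2$ variables. Put $P_m=P(m(m+5)/2)$.

**Theorem 1:** *Let $K$ be real and $h\ge0$. For every $a\in K^{m^h}$, every $w\in D_{m^h}(K)$ and every admissible $\varphi$,*
$$
\ell_d\big(S(a)\varphi(w)\big)\le P_m\big(2(3m)^h-m^h\big).
$$

*Proof:* We use induction on $h$, for all admissible functions at once.

For $h=0$ we have $w=x^2$ with $x\in K$. The function $\varphi(X_2^2)$ lies between two positive constants on $\mathbb R$. Lemma 2 applies to $X_1^d\varphi(X_2^2)$, regarded as a function of $m(m+5)/2$ variables, and gives the bound $P_m$.

Assume the claim for $h$, and put $n=m^h$. Let $a\in K^{mn}$ and $w\in D_{mn}(K)$. Cut $a$ into vectors $t_1,\dots,t_n\in K^m$, and write
$$
w=|x_1|^2+\dots+|x_m|^2,\qquad x_i\in K^n.
$$
Let $x_0=(1,0,\dots,0)\in K^n$, and let $\Gamma$ be the Gram matrix of $x_0,\dots,x_m$. Then $\Gamma_{00}=1$ and $\rho(\Gamma)=w$.

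Take $\psi$, $\tau_j$ and $\Phi$ from Proposition 2, and define
$$
y_j=\big(\langle b_j,t_1\rangle,\dots,\langle b_j,t_n\rangle\big)\in K^n .
$$
Evaluating (3) at $(t_l,\Gamma)$ and summing over $l$ gives
$$
S(a)\varphi(w)=\sum_{l=1}^n\Phi(t_l,\Gamma)+\sum_{j=1}^{3m}S(y_j)\,\psi(\tau_j(\Gamma)).
$$
Each term of the first sum has length at most $P_m$, by Proposition 2 and Lemma 2. The induction hypothesis applies to each term of the second sum, because $\psi$ is admissible and $\tau_j(\Gamma)\in D_n(K)$ by Proposition 1(ii). The total length is at most
$$
P_m\Big(m^h+3m\big(2(3m)^h-m^h\big)\Big)\le P_m\big(2(3m)^{h+1}-m^{h+1}\big).
$$
This completes the induction. ∎

The applications use the following form of this result.

**Theorem 2:** *Let $\varepsilon>0$, let $K$ be real, and let $a\in K^N$ and $v\in K$. Suppose that $v-\alpha$ and $\beta-v$ lie in $D_N(K)$ for some rationals $0<\alpha\le\beta$. Then*
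$$
\ell_d\big(vS(a)\big)\le C N^{1+\varepsilon}.
$$
*In particular, the bound does not depend on $\alpha$ or $\beta$.*

*Proof:* Let $h$ be least with $m^h>N$, so that $m^h\le mN$. Put $\beta'=\beta+1$. Then $\beta'-v$ is a nonzero element of $D_{m^h}(K)$, and Fact 1 gives
$$
w=\frac{v-\alpha}{\beta'-v}\in D_{m^h}(K),\qquad v=\frac{\alpha+\beta'w}{1+w}.
$$
Since $0<\alpha<\beta'$, the function
$$
\varphi(T)=\frac{(\alpha+\beta'T)(1+T)^{d-1}}{(1+T)^d+(\alpha+\beta'T)^d}
$$
is admissible. It satisfies $\varphi(w)=v/(1+v^d)$, so
$$
vS(a)=(1+v^d)\,S(a)\varphi(w).
$$
Theorem 1 now gives
$$
\ell_d\big(vS(a)\big)\le4P_m(3m)^h\le4P_m\,(mN)^{1+\log3/\log m}. \tag{5}
$$
Choose the power of two $m$ so that $m^\varepsilon\ge3$. ∎

## IV. Levels and Pythagoras Numbers

Theorem 2 concerns real fields. We reach nonreal fields by applying it to a rational function field over $\mathbb Q$ and then specializing.

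### A. Higher Levels

**Theorem 3:** *For every $\varepsilon>0$ and every nonreal field $K$,*
$$
s_2(K)\le s_d(K)\le C\,s_2(K)^{1+\varepsilon}.
$$

*Proof:* The first inequality holds because $d$-th powers are squares. In positive characteristic, the form $X_0^d+\dots+X_d^d$ has a nontrivial zero over the prime field by the Chevalley–Warning theorem. Hence $s_d(K)\le d$.

Suppose that $K$ has characteristic zero. Put $N=s_2(K)$ and choose $\xi\in K^N$ with $|\xi|^2=-1$. In $\mathbb Q(X_1,\dots,X_N)$, consider
$$
v=\frac{1+|X|^2}{2+|X|^2},\qquad v-\frac12=\frac{|X|^2}{2(2+|X|^2)},\qquad 1-v=\frac1{2+|X|^2}.
$$
By Fact 1, the last two elements are sums of $n$ squares, where $n\le6N$ is the least power of two with $n\ge N+2$. Theorem 2, with $a=(1,0,\dots,0)$, shows that $v$ is a sum of at most $CN^{1+\varepsilon}$ $d$-th powers in $\mathbb Q(X)$, and hence in $K(X)$.

The function $v$ is defined at $\xi$, with $v(\xi)=0$ and $\nabla v(\xi)=2\xi\ne0$. Lemma 1(b) finishes the proof. ∎

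### B. Higher Pythagoras Numbers

In the real case we follow Becker [4] in factoring a sum of $d$-th powers into a standard element and a bounded multiplier. Theorem 2 controls the length of their product.

**Theorem 4:** *For every $\varepsilon>0$ and every field $K$ of characteristic zero,*
$$
\tfrac12\,p_2(K)\le p_d(K)\le C\,p_2(K)^{1+\varepsilon}.
$$

*Proof:* First let $K$ be real. For the upper bound we may assume that $N=p_2(K)$ is finite. Let $f=S(b)\ne0$, where $b$ has arbitrary length $L$. Choose $a\in K^N$ with $|a|^2=|b|^2$, and put $v=f/S(a)$. By (2),
$$
L^{1-k}\le v\le N^{k-1}
$$
in every ordering. Thus $v-L^{1-k}$ and $N^{k-1}-v$ are sums of squares, and so they lie in $D_N(K)$. Theorem 2 gives $\ell_d(f)\le CN^{1+\varepsilon}$, independently of $L$.

For the lower bound we may assume that $M=p_d(K)$ is finite. Let $n$ be the power of two with $M\le n<2M$. Given a nonzero $a\in K^L$, choose $b\in K^M$ with $S(a)=S(b)$. By (2), the quotient $|a|^2/|b|^2$ lies between $1/M$ and $L$ in every ordering. It is a sum of $d$-th powers by Fact 2(a), so it lies in $D_M(K)$. Multiplying by $|b|^2$ and using Fact 1 gives $|a|^2\in D_n(K)$. Hence $p_2(K)<2M$.

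Now let $K$ be nonreal. The polynomials $(T+j)^d$, $0\le j\le d$, form a basis of the rational polynomials of degree at most $d$. So there are integers $c\ne0$ and $c_0,\dots,c_d$, depending only on $d$, with
$$
cT=\sum_{j=0}^d c_j(T+j)^d.
$$
Substituting $T=f/c$ shows that $\ell_d(f)\le s_d(K)\sum_j|c_j|$ for every $f\in K$. The upper bound follows from Theorem 3 and $s_2(K)\le p_2(K)$. Finally, every element is a difference of two squares, so
$$
p_2(K)\le s_2(K)+1\le s_d(K)+1\le2p_d(K).
$$
This proves the lower bound. ∎

There are fields of characteristic zero with arbitrarily large finite level, so the exponent one cannot be lowered in either theorem. Combining Theorem 4 with Pfister's bound [2] also gives
$$
p_d\big(\mathbb R(X_1,\dots,X_n)\big)\le C\,2^{(1+\varepsilon)n}.
$$

The loss $N^\varepsilon$ can be made more precise. Theorem 4 with $\varepsilon=1$ and Fact 3 give $P_m\le2^{O(m^2)}$. Taking $m$ of order $(\log N)^{1/3}$ in (5) yields the bound $N^{1+O(1/\log\log N)}$ in Theorem 2, and hence in Theorems 3 and 4.

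## V. Products of Sums of Powers

We now turn to Becker's conjecture. The bound on the Pythagoras number in Fact 3 is too large to use here. We therefore verify the hypothesis of Theorem 2 directly, with short certificates for the inequalities (2).

**Lemma 3:** *Let $K$ be real, let $n\ge2$ be a power of two, and let $x\in K^n$. Then $|x|^d-S(x)$ and $n^{k-1}S(x)-|x|^d$ are sums of $O(n\log n)$ squares in $K$. The implied constant depends only on $d$.*

*Proof:* See Appendix C. ∎

**Theorem 5:** *Let $\varepsilon>0$ and let $F$ be a real field. Let $X$ and $Y$ be tuples of $r$ and $s$ independent variables, and put $N=\max(r,s)$. Then, in $F(X,Y)$,*
$$
C^{-1}N^{1-\varepsilon}\le\ell_d\big(S(X)S(Y)\big)\le CN^{1+\varepsilon}.
$$
*Moreover, $(X_1^2+\dots+X_r^2)^{d/2}$ is a sum of at most $Cr^{1+\varepsilon}$ $d$-th powers in $F(X)$.*

*Proof:* See Appendix D. ∎

Take $F=\mathbb Q$, $\varepsilon=1/2$ and $r=s$ sufficiently large. Theorem 5 gives an identity (1) with $n<rs$, and this identity remains valid over every field of characteristic zero. The answer to [13, Question 5.1] is therefore negative for every real field and every even $d\ge4$.

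Polynomial identities over a real field do require $rs$ terms [13, Theorem 4.1]. *Allowing denominators thus lowers the length of the product of two generic sums of $N$ $d$-th powers from $N^2$ to $N^{1+o(1)}$.*

## VI. Conclusion

We have determined the exponent of growth of the higher levels and higher Pythagoras numbers in terms of the ordinary ones. *For every even $d$, this exponent is one.* The same recursion gives an approximate form of Pfister's multiplication law for $d$-th powers, again with the optimal exponent, and disproves Becker's conjecture over real fields.

Two questions are not settled here. We do not know whether the factor $N^\varepsilon$ can be removed, since our recursion loses a factor of three at each step. We also have not computed the constants, so we do not know the smallest size at which Becker's conjecture fails.

## Appendix

### A. Proof of Lemma 1

Part (a) is trivial for $f=0$, so assume $f\ne0$. Let $u_1,\dots,u_c$ be a regular system of parameters of the local ring $\mathcal O$ of affine space at $\xi$. In case (b), the hypotheses allow us to take $u_1=f$.

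The completion of $\mathcal O$ is $K[[u_1,\dots,u_c]]$. Assign to each nonzero power series its lexicographically least exponent. This defines a valuation $\nu$ on $K(X)$ with value group $\mathbb Z^c$ and residue field $K$. Every $g\in\mathcal O$ has $\nu(g)\ge0$ and residue $g(\xi)$.

Write $f=z_1^q+\dots+z_M^q$ with $\nu(z_1)$ minimal. Then
$$
g=\frac f{z_1^q}=1+\sum_{i=2}^M\Big(\frac{z_i}{z_1}\Big)^q
$$
has $\nu(g)\ge0$, and its residue $\bar g$ is $1$ plus a sum of $M-1$ $q$-th powers in $K$.

In case (a), we have $\bar g\ne0$ because $K$ is real. Hence $q\nu(z_1)=\nu(f)\ge0$. All the $z_i$ then have nonnegative value, and taking residues proves the claim.

In case (b), the value $\nu(f)=(1,0,\dots,0)$ is not divisible by $q$. Hence $\nu(g)\ne0$ and $\bar g=0$. Thus $-1$ is a sum of $M-1$ $q$-th powers in $K$. ∎

### B. Proof of Proposition 1

*Choice of constants.* Let $e_j=(1,j,\dots,j^m)$ for $1\le j\le3m$. Let $u,u'\in\mathbb R^{m+1}$ be unit vectors, and let $t\in\mathbb R^m$ satisfy $S(t)=1$. The product
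$$
\langle e_j,u\rangle\langle e_j,u'\rangle\langle b_j,t\rangle
$$
is a nonzero polynomial in $j$ of degree at most $3m-1$. It cannot vanish at all of $1,\dots,3m$. By compactness there is $\eta>0$, depending only on $m$ and $d$, such that
$$
\max_{1\le j\le3m}\ \min\big\{\langle e_j,u\rangle^2,\ \langle e_j,u'\rangle^2,\ \langle b_j,t\rangle^d\big\}\ge\eta \tag{6}
$$
for all such $u,u',t$. Put $\delta=\big(2mR^2\sqrt{m+1}\big)^{-1}$, and choose a positive integer $J$ with
$$
\delta\eta\,(1+\delta)^{2J}\ge2+\max_j|e_j|^2. \tag{7}
$$

*Definition of the tests.* For $\Gamma\in\mathcal G$, let $\sigma=(\operatorname{Tr}\Gamma^2)^{1/2}$. Since $\Gamma_{00}=1$, we have $\sigma\ge1$. Define
$$
g_j=\sum_{i\text{ even}}\binom Ji\sigma^{-i}\,\Gamma^ie_j,\qquad
g_j'=\sum_{i\text{ odd}}\binom Ji\sigma^{-i-1}\,\Gamma^ie_j,
$$
where $0\le i\le J$, and put
$$
\tau_j(\Gamma)=\langle g_j,\Gamma g_j\rangle\langle g_j',\Gamma g_j'\rangle-\langle g_j,\Gamma g_j'\rangle^2 .
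$$
Only even powers of $\sigma$ occur. Hence the entries of $g_j$ and $g_j'$, and the functions $\tau_j$, are regular.

*Proof of (i).* The symmetric matrix $A=\Gamma/\sigma$ has all its eigenvalues in $[-1,1]$. Put
$$
f_j^\pm=(I\pm A)^Je_j=g_j\pm\sigma g_j'.
$$
The change from $(g_j,g_j')$ to $(f_j^+,f_j^-)$ has determinant $-2\sigma$. Replacing $\Gamma$ by $A$ divides a $2\times2$ Gram determinant by $\sigma^2$. Therefore
$$
4\tau_j(\Gamma)=\langle f_j^+,Af_j^+\rangle\langle f_j^-,Af_j^-\rangle-\langle f_j^+,Af_j^-\rangle^2. \tag{8}
$$
Since $|f_j^\pm|^2\le4^J|e_j|^2$, the right side is bounded on $\mathcal G$.

*Proof of (ii).* Evaluate $g_j$ and $g_j'$ at the given Gram matrix over $K$, and set
$$
y=\sum_{i=0}^m(g_j)_i\,x_i,\qquad y'=\sum_{i=0}^m(g_j')_i\,x_i .
$$
These vectors lie in $K^n$, and $\tau_j(\Gamma)=|y|^2|y'|^2-\langle y,y'\rangle^2$. If $y=0$, this is zero. Otherwise $|y|^2\ne0$ because $K$ is real, and
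$$
\tau_j(\Gamma)=|y|^2\,\Big|y'-\frac{\langle y,y'\rangle}{|y|^2}\,y\Big|^2 .
$$
This lies in $D_n(K)$ by Fact 1.

*Proof of (iii).* Let $\lambda_+$ and $-\lambda_-$ be the largest and smallest eigenvalues of $\Gamma$. We have $\lambda_+\ge\Gamma_{00}=1$. Since $\rho(\Gamma)\le-1/R$, some diagonal entry is at most $-1/(mR)$, so $\lambda_-\ge1/(mR)$. Also $|\operatorname{Tr}\Gamma|=|1+\rho(\Gamma)|\le R$, and
$$
\lambda_+-m\lambda_-\le\operatorname{Tr}\Gamma\le m\lambda_+-\lambda_- .
$$
It follows that
$$
\lambda_+\le R+m\lambda_-\le2mR^2\lambda_-,\qquad \lambda_-\le R+m\lambda_+\le2mR^2\lambda_+ .
$$
As $\sigma\le\sqrt{m+1}\,\max(\lambda_+,\lambda_-)$, the matrix $A$ has an eigenvalue at least $\delta$ and an eigenvalue at most $-\delta$.

Let $u_0,\dots,u_m$ be an orthonormal eigenbasis of $A$, with eigenvalues $\mu_0\ge\dots\ge\mu_m$. By homogeneity it suffices to treat $S(t)=1$; for $t=0$, the index obtained from any nonzero $t$ works. Apply (6) to $u_0$, $u_m$ and $t$, and fix the resulting $j$. Then $\langle b_j,t\rangle^d\ge\eta$, and
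$$
\langle f_j^+,Af_j^+\rangle=\sum_{i=0}^m\mu_i(1+\mu_i)^{2J}\langle e_j,u_i\rangle^2
\ \overset{(a)}{\ge}\ \delta\eta(1+\delta)^{2J}-|e_j|^2\ \overset{(b)}{\ge}\ 2 .
$$
In (a) we keep the term $i=0$ and use $\mu(1+\mu)^{2J}\ge-1$ on $[-1,1]$ for the other terms. Step (b) is (7).

The same argument applied to $-A$ and $u_m$ gives $\langle f_j^-,Af_j^-\rangle\le-2$. By (8), $\tau_j(\Gamma)\le-1$. ∎

### C. Proof of Lemma 3

All implied constants in this proof depend only on $d$. Let $y,z\in D_{2^i}(K)$. By Fact 1, every monomial in $y$ and $z$ lies in $D_{2^i}(K)$. We have the identities
$$
(y+z)^k-y^k-z^k=\sum_{j=1}^{k-1}\binom kj y^jz^{k-j},
$$
$$
2^{k-1}(y^k+z^k)-(y+z)^k=\frac12\sum_{j=1}^{k-1}\binom kj(y^j-z^j)(y^{k-j}-z^{k-j}).
$$
Each product $(y^j-z^j)(y^{k-j}-z^{k-j})$ equals $(y-z)^2$ times a sum of $j(k-j)$ monomials. Multiplication by an integer power of $2$ at most doubles the number of squares needed. Hence both left sides are sums of $O(2^i)$ squares.

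Write $n=2^\kappa$. For $0\le i\le\kappa$, cut $x$ into consecutive blocks of length $2^i$, and let $E_i$ be the sum of $|x'|^d$ over these blocks $x'$. Then $E_0=S(x)$ and $E_\kappa=|x|^d$.

For $i<\kappa$, apply the two identities to the $n/2^{i+1}$ pairs of blocks that merge at the next level. This shows that $E_{i+1}-E_i$ and $2^{k-1}E_i-E_{i+1}$ are sums of $O(n)$ squares. The lemma follows from the telescoping sums
$$
|x|^d-S(x)=\sum_{i=0}^{\kappa-1}(E_{i+1}-E_i),
$$
$$
n^{k-1}S(x)-|x|^d=\sum_{i=0}^{\kappa-1}2^{(k-1)(\kappa-1-i)}\big(2^{k-1}E_i-E_{i+1}\big).
$$
∎

### D. Proof of Theorem 5

*Upper bounds.* We prove these for nonzero vectors $x,y\in K^N$ over an arbitrary real field $K$. Pad them to length $n$, where $n\ge2$ is a power of two with $N\le n\le2N$. Put $\gamma=n^{1-k}$. For any nonzero $z\in K^n$, put $u_z=S(z)/|z|^d$.

By Lemma 3 and Fact 1, there is a power of two $M\ge n$, with $M=O(n\log n)$, such that
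$$
\gamma,\quad u_z,\quad 1-u_z,\quad u_z-\gamma\ \in\ D_M(K) \tag{9}
$$
for every nonzero $z\in K^n$.

Use Fact 1 to choose $z\in K^n$ with $|z|^2=|x|^2|y|^2$. Then $S(x)S(y)=vS(z)$, where $v=u_xu_y/u_z$. Direct expansion gives
$$
u_z\,(v-\gamma^2)=(u_x-\gamma)u_y+\gamma(u_y-\gamma)+\gamma^2(1-u_z),
$$
$$
\gamma u_z\,(\gamma^{-1}-v)=(u_z-\gamma)+\gamma(1-u_x)+\gamma u_x(1-u_y).
$$
Divide these identities by $u_z$ and $\gamma u_z$, respectively. By (9) and Fact 1, each resulting term on the right lies in $D_M(K)$. Hence $v-\gamma^2$ and $\gamma^{-1}-v$ lie in $D_{3M}(K)$. Theorem 2, applied with $\varepsilon/2$, gives
$$
\ell_d\big(S(x)S(y)\big)=O\big((n\log n)^{1+\varepsilon/2}\big)=O\big(N^{1+\varepsilon}\big).
$$

Similarly, $|x|^d=u_x^{-1}S(x)$. Both
$$
u_x^{-1}-1=\frac{1-u_x}{u_x}\qquad\text{and}\qquad \gamma^{-1}-u_x^{-1}=\frac{u_x-\gamma}{\gamma u_x}
$$
lie in $D_M(K)$. Theorem 2 gives $\ell_d(|x|^d)=O(N^{1+\varepsilon})$. Taking $K=F(X)$ and $N=r$ proves the last assertion of the theorem.

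*Lower bound.* By symmetry, assume $r=N$. Suppose that $S(X)S(Y)$ is a sum of $M'$ $d$-th powers in $F(X,Y)$. Apply Lemma 1(a) over the real field $F(X)$ at $Y=(1,0,\dots,0)$. It shows that $S(X)$ is a sum of $M'$ $d$-th powers in $F(X)$, and hence of $M'$ squares.

Let $C_0$ be the constant of Theorem 3. Bounded values of $N$ can be absorbed into $C$, so assume $N\ge C_0+1$. Let $n$ be the largest power of two with $C_0n^{1+\varepsilon}\le N-1$. By Fact 1 there is an extension $L$ of $F$ with $s_2(L)=n$.

Theorem 3 gives $s_d(L)\le N-1$. Hence $S$ has a zero $\xi=(1,\xi_2,\dots,\xi_N)\in L^N$, and $\nabla S(\xi)\ne0$ because $L$ has characteristic zero. Lemma 1(b), applied over $L$ with $q=2$, now gives
$$
M'>s_2(L)=n>\frac12\Big(\frac{N-1}{C_0}\Big)^{1/(1+\varepsilon)}.
$$
Since $1/(1+\varepsilon)\ge1-\varepsilon$, the lower bound follows. ∎
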